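# Analytic partial regularity of the free boundary in the thin and classical obstacle problems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the free boundary of every solution of the Signorini problem in $\mathbb R^n$ is a real-analytic manifold outside a closed set of Hausdorff dimension at most $n-3$. For the classical obstacle problem with analytic data we prove the same statement with $n-2$ in place of $n-3$. Both bounds are sharp.

## 1. Introduction

A solution of the Signorini (thin obstacle) problem in $B_1\subset\mathbb R^n$ is a continuous function $u$, even in $x_n$, such that
$$u\ge0\ \text{on }\{x_n=0\},\qquad \Delta u\le0,\qquad \Delta u=0\ \text{outside }\Lambda=\{x_n=0,\ u=0\}.\tag{1}$$
The free boundary $\Gamma$ is the boundary of $\Lambda$ in $\{x_n=0\}$. Let $\Gamma_\kappa$ be the set of its points with Almgren frequency $\kappa$.

The planar case was settled by Lewy [Le]. In any dimension, $\Gamma_{3/2}$ is a $C^{1,\alpha}$ manifold [ACS]. Koch, Petrosyan and Shi [KPS] proved that it is analytic; see also [DS]. However, $\Gamma\setminus\Gamma_{3/2}$ can have full dimension $n-2$.

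Focardi and Spadaro [FoS] proved that $\Gamma$ is rectifiable and that, outside a set of dimension at most $n-3$,
$$\kappa\in\{2m-\tfrac12,\ 2m,\ 2m+1:\ m\ge1\}.\tag{2}$$
Particular frequencies are studied in [GP, CSV, FJ, SY], and generic solutions in [FR]. Fernández-Real [F] recently showed that free boundary points of odd frequency exist.

The best result on the whole free boundary of an arbitrary solution is due to Franceschini and Serra [FrS]: outside a set of dimension at most $n-3$, it is covered by countably many $C^{1,1}$ manifolds. They name as the main question whether $\Gamma$ is $C^\infty$ after removing a lower-dimensional set. They also ask whether the good points of frequency $\frac72,\frac{11}2,\dots$ form an open set or can be Cantor-like.

**Theorem A.** *Let $u$ solve (1), $n\ge3$. There is a relatively closed set $S\subset\Gamma$ with $\dim_{\mathcal H}S\le n-3$ such that, near each point of $\Gamma\setminus S$, the free boundary is a real-analytic hypersurface of $\{x_n=0\}$ with constant frequency $\kappa$. Near such a point, either*

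* *$\kappa\in\{\frac32,\frac72,\dots\}$ and $\Lambda$ is one closed side of $\Gamma$; or*
* *$\kappa\in\{2,4,\dots\}$, $\Lambda=\Gamma$, and $u$ is harmonic.*

*In particular, the free boundary points of odd frequency have dimension at most $n-3$.*

This answers the first question, and the second up to a set of dimension $n-3$. It also covers analytic obstacles, by subtracting their local even harmonic extension.

Now consider the classical obstacle problem
$$\Delta u=f\chi_{\{u>0\}},\qquad u\ge0,\qquad f>0\ \text{real analytic}.\tag{3}$$
The regular part of the free boundary is analytic [C, KN]. In the plane, Sakai [Sa] showed that the singular set consists of isolated points and analytic arcs. In higher dimensions the best result is that of Franceschini and Zatoń [FZ], following [FiS, FRS]: outside a set of dimension $n-2$, the singular set is locally contained in a $C^\infty$ hypersurface.

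**Theorem B.** *Let $u$ solve (3) in $B_1\subset\mathbb R^n$, $n\geq 2$. Outside a relatively closed set $S$ with $\dim_{\mathcal H}S\le n-2$, the free boundary is a real-analytic hypersurface. Near each singular point outside $S$, this hypersurface is the whole set $\{u=0\}$, and $\Delta u=f$.*

In contrast to the covering results, both theorems say that the free boundary itself is a manifold. This is false for $C^\infty$ data [FR, FZ]. Sharpness is shown by the even harmonic polynomial with trace $x_1^2x_2^2$ in Theorem A, and by $(x_1^2+x_2^2)/4$ in Theorem B.

**Method.** Near a sufficiently large set of points of frequency $\kappa$, the solution resembles a two-dimensional one along a curved edge, up to a defect $e^{-L}$. We prove three-ball inequalities
$$L(\text{middle ball})\ \ge\ c\,\min\{L(\text{small ball}),\ M\cdot L(\text{large ball})\}$$
in which $M$ is arbitrarily large and **$c$ does not depend on $M$**. They come from repeatedly improving the exponent by a fixed factor, with an arbitrarily small loss of radius each time. A maximum principle then forces the defect to vanish.

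For half-integer and odd $\kappa$, the improvement comes from linearization and sharp analytic continuation along the edge (§§3–4). For even $\kappa$ and for (3), it comes from positivity of the contact measure, in the spirit of Pringsheim's theorem (§5).

## 2. Preliminaries

Put $d=n-2$ for (1) and $d=n-1$ for (3). Adding a dummy variable, we may assume $d\ge2$. Write $x=(y,s,t)\in\mathbb R^d\times\mathbb R\times\mathbb R$, with $t$ absent for (3), and $X=\{t=0\}$. Balls in $\mathbb R^d$ are denoted $B'_r$. A *point over $y$* is a point $(y,s,0)$ with $|s|\le2$. We put $u_{x,r}=r^{-\kappa}u(x+r\,\cdot)$ and fix
$$h_j=10^{-2}(j+1)^{-2},\qquad R_0=1,\qquad R_{j+1}=R_j-10h_j>0.8 .$$

### Standard facts about (1)

See [ACS, GP, PSU].

**(S1)** Solutions satisfy interior $C^{1,1/2}$ estimates in $\{t\ge0\}$. Two solutions satisfy $(u-U)\Delta(u-U)\ge0$, and $|u-U|$ is subharmonic.

**(S2)** Frequency is upper semicontinuous in the point and the solution. Normalized blow-ups on $\Gamma_\kappa$ are nonzero and $\kappa$-homogeneous. They are translation invariant along each of their points of frequency at least $\kappa$. Up to a factor and a reflection, the two-dimensional ones are $p=p_\kappa(s+i|t|)$, with $\kappa$ as in (2). Here $p_\nu(z)=-\operatorname{Im}z^\nu$ if $\kappa$ is odd, and $p_\nu(z)=\operatorname{Re}z^\nu$ otherwise.

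**(S3)** For $x\in X$, the Weiss energy $W(x,r)=\int_{B_1}|\nabla u_{x,r}|^2-\kappa\int_{\partial B_1}u_{x,r}^2$ satisfies $\partial_rW=2r\int_{\partial B_1}(\partial_ru_{x,r})^2$.

Define
$$Z(\varepsilon)=\{x\in X:\ W(x,\varepsilon)\ge-\varepsilon\}.$$
These sets are closed, increase with $\varepsilon$, and contain $\Gamma_\kappa$. For $r\le1$, passing from $u$ to $u_{x,r}$ sends $Z(\varepsilon)$ into $Z(\varepsilon/r)$. Passing back sends $Z(\varepsilon)$ into $Z(\varepsilon)$.

### Holomorphic functions

Let $\mathbb L_r$ be the ball of radius $r$ for the Lie norm $\|y+i\eta\|=(|y|^2+|\eta|^2+2|y\wedge\eta|)^{1/2}$. We also use the thinner domains
$$\mathbb D_\rho=\bigcup_{y\in B'_\rho}\big(y+\mathbb L_{(\rho-|y|)/10}\big)\subset\mathbb L_\rho\subset\mathbb C^d .$$
We need two classical facts.

**(L)** A homogeneous polynomial bounded by $1$ on the real unit ball is bounded by $1$ on $\mathbb L_1$. This is Bernstein's growth inequality for trigonometric polynomials, applied in the plane spanned by $y$ and $\eta$. In particular, harmonic functions in $B_r$ extend to $\mathbb L_r\subset\mathbb C^n$, with interior estimates.

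**(T)** If $g$ is holomorphic on the unit disc, $|g|\le1$, and $|g|\le\varepsilon$ on $(-1,1)$, then $|g(\tau)|\le\varepsilon^{ch}$ for $|\tau|\le1-h$, and $|g(\tau)|\le\varepsilon^{1/2}$ for $|\tau|\le\frac14$.

The next lemma rests on a Remez inequality for fractal sets; compare [BB].

**Lemma 1.** *Let $\alpha>d-1$, $C_0\ge1$, $\eta\in(0,1)$, $N\ge2/\eta$, and let $\rho_0$ be small in terms of $d,\alpha,C_0,\eta$. Let $\mathfrak m$ be a probability measure on $B'_{\rho_0}$ with $\mathfrak m(B'_r(y))\le C_0(r/\rho_0)^\alpha$ for all $y$ and all $r\ge\rho_0^{\eta N}$. If $g$ is holomorphic on $\mathbb L_1$, $|g|\le1$, and $|g|\le\rho_0^N$ on $\operatorname{supp}\mathfrak m$, then*
$$|g(\zeta)|\le\max\{\|\zeta\|,\rho_0\}^{(1-\eta)N}.$$

*Proof.* Let $P$ be the Taylor polynomial of $g$ of degree $\lfloor N\rfloor$. Then $|g-P|\le2(4\rho_0)^N$ on $\mathbb L_{4\rho_0}$. Dilate by $1/\rho_0$, and set $A=\sup_{\mathbb L_4}|P|$, $G=N^{-1}\log(|P|/A)$ and $r_0=\rho_0^{\eta N-1}$.

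By Chebyshev's inequality, $G\ge-C$ somewhere in $B_1'$. Factoring $P$ on real lines gives
$$\int_{B_2'}|G|\le C,\qquad \int_{B_2'}|G(y+v)-G(y)|\,dy\le C|v|\log(4/|v|)\quad(|v|\le2).$$
Let $G_r(y)$ be the mean of $G$ on $B'_r(y)$. By Fubini's theorem, for $r_0\le r\le1$,
$$\int|G_r-G_{r/2}|\,d\mathfrak m\le Cr^{\alpha-d+1}\log(4/r).$$
These bounds are summable over dyadic $r$. Hence $G\ge-C$ at some point within distance $2r_0$ of $\operatorname{supp}\mathfrak m$, and
$$e^{-CN}A\le3(4\rho_0)^N+Cr_0A .$$
Since $r_0\le\rho_0^{\eta N/2}$, the last term can be absorbed. In the original variables, $|g|\le(C\rho_0)^N\le\rho_0^{(1-\eta)N}$ on $\mathbb L_{\rho_0}$. Apply the three-circles theorem on complex lines through $0$. ∎

### A maximum principle

**Lemma 2.** *For every $c\in(0,1)$ there are $M,C$ with the following property. Let $\frac12\le R\le1$, $|y_0|\le\frac14$, $0<r<10^{-2}$, and $F:B_R'\to[F_0,\infty]$ with $F_0>0$. Suppose that*
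$$F(y')\ge c\min\Big\{F(y),\ M\inf_{B'_{20r}(y)}F\Big\}\quad\text{whenever }B'_{20r}(y)\subset B_R',\ |y'-y|\le r/8,\tag{4}$$
*and that for $y=y_0$ this holds with the entry $F(y)$ deleted. Then $F(y)\ge C^{-1}F_0\,e^{(R-|y|)/r}$.*

*Proof.* Let $w$ be the Minkowski gauge of $B_R'$ centred at $y_0$. It is $4$-Lipschitz, and has slope at least $4/5$ along rays from $y_0$. Choose $A\geq2$ with $ce^{A/10}>2$, and then $M$ with $cM>2e^{84A}$.

We may assume $m=\inf Fe^{Aw/r}<\infty$. Take $y'$ where this product is less than $2m$. Suppose $R-|y'|\ge21r$. If $|y'-y_0|\le r/8$, put $y=y_0$. Otherwise obtain $y$ by moving $y'$ a distance $r/8$ towards $y_0$; then $F(y)\ge\frac12e^{A/10}F(y')$. In both cases $\inf_{B'_{20r}(y)}F\ge\frac12e^{-84A}F(y')$. This contradicts (4).

Thus $w(y')\ge1-84r$, so $m\ge\frac12F_0e^{A/r-84A}$. The claim follows. ∎

## 3. The linear problem along an analytic edge

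In §§3–4, $\kappa$ is $2m-\frac12$ or $2m+1$. Unless otherwise indicated, $\nu$ runs over the positive numbers among $\kappa,\kappa-1,\kappa-2,\dots$.

Given $\gamma(y)$, put $q=(1+\nabla\gamma\cdot\nabla\gamma)^{1/2}$ and
$$\Psi(y,\xi)=(y,\ \gamma(y)+q(y)\xi_1,\ \xi_2),\qquad \xi=\xi_1+i\xi_2,\quad\xi_2\ge0 .$$
In these coordinates the Laplacian is
$$\mathcal L=q^{-2}\partial_{\xi_1}^2+\partial_{\xi_2}^2+\sum_j\Big(\partial_{y_j}-\frac{\partial_j\gamma+\xi_1\partial_jq}{q}\partial_{\xi_1}\Big)^2=\Delta_\xi-Q_1-Q_0 .$$
Here $Q_1$ lowers homogeneity in $\xi$ by one and has order one in $y$. The operator $Q_0$ preserves homogeneity and has order two in $y$. Also $q\mathcal L=\operatorname{div}(\mathsf A\nabla)$, with $\mathsf A$ close to $I$ if $\|\gamma\|_{C^3}\le\varepsilon_0$, a small fixed constant. These formulas make sense for complex-valued $\gamma$.

A *linear solution* in the half-ball $B_\rho^+$ is an $H^1$ solution of $\mathcal LV=0$ which vanishes on $T=\{\xi_2=0,\ p(\xi)=0\}$ and satisfies the Neumann condition on the rest of $\{\xi_2=0\}$.

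The following edge expansion is of a standard type; compare [DS].

**Lemma 3.** *Let $\gamma$ be smooth and complex-valued, with $\|\nabla\gamma\|_{C^2}\le\varepsilon_0$. A linear solution in $B_1^+$ with $\|V\|_{H^1}\le1$ satisfies*
$$V=\sum_\nu V_\nu(y,\xi)+O(|\xi|^{\kappa+1/4})\quad\text{in }B^+_{1/2}.\tag{5}$$
*Each $V_\nu$ is a smooth function of $y$ with values in a fixed finite-dimensional space of $\nu$-homogeneous functions satisfying the boundary conditions. Each bound depends on only finitely many derivatives of $\gamma$. With $V_\nu=0$ for $\nu\le0$,*
$$\Delta_\xi V_\kappa=Q_1V_{\kappa-1}+Q_0V_{\kappa-2}.\tag{6}$$

*Proof.* Write $F=O^*(|\xi|^\lambda)$ if $|\partial_y^I\partial_\xi^JF|\le C_{IJ}|\xi|^{\lambda-|J|}$ locally, for all $I,J$.

By difference quotients, all $\partial_y^IV$ are locally in $H^1$, and hence bounded in $H^1$ on slices $y=\text{const}$. Since they vanish on $T$, Poincaré's inequality bounds their mean squares on half-annuli. Scaled elliptic estimates give $V=O^*(1)$.

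Suppose that $F=O^*(1)$ satisfies the boundary conditions and $\Delta_\xi F=O^*(|\xi|^{\lambda-2})$, where $0<\lambda\in\frac34+\mathbb Z$. Separation of variables on slices gives
$$F=\sum_{\nu\in\kappa+\mathbb Z,\ 0<\nu<\lambda}c_\nu(y)p_\nu+O^*(|\xi|^\lambda).\tag{7}$$

In the half-integer case, let $\mathcal E$ be spanned by the functions $\operatorname{Re}(\xi^k\bar\xi^l)$ with $k\in\frac12+\mathbb Z$ and $l\in\mathbb N_0$. In the odd case, let it be spanned by the polynomials odd in $\xi_2$. In both cases the coefficients are smooth functions of $y$. Elements of $\mathcal E$ satisfy the boundary conditions, and $Q_0,Q_1$ preserve $\mathcal E$. The operator $\Delta_\xi$ is onto in each degree, since $\Delta_\xi(\xi^{k+1}\bar\xi^{l+1})=4(k+1)(l+1)\xi^k\bar\xi^l$.

Suppose $V=G+O^*(|\xi|^\lambda)$, where $G\in\mathcal E$ has only terms of positive degree. Solve $\Delta_\xi G'=(Q_0+Q_1)G$ termwise and apply (7) to $V-G'$. This improves $\lambda$ to $\lambda+1$. Starting from $G=0$ and $\lambda=-\frac14$ gives (5). Comparing degrees gives (6). ∎

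We now continue $V_\nu$ holomorphically by deforming the domain into $\mathbb C^d$. This is a form of complex scaling, or of Angenent's parameter trick; compare [KRS]. Part (ii) is the sharp statement that we need.

**Lemma 4.** *Let $V$ be a linear solution in $B_\rho^+$, $\rho\le1$, with $\|V\|_{L^2}\le1$. Let $h>0$ be small.*

(i) *If $\gamma$ is holomorphic with $\|\gamma\|_{C^3(\mathbb D_\rho)}\le\varepsilon_0$, then each $V_\nu$ extends holomorphically to $\mathbb D_{\rho-h}$ with bound $Ch^{-C}$. Also, (5) holds in $B^+_{\rho-h}$ with constant $Ch^{-C}$.*

(ii) *If $\gamma$ is holomorphic with $\|\gamma\|_{C^3(\mathbb L_\rho)}\le\varepsilon(h)$, then each $V_\nu$ extends holomorphically to $\mathbb L_{\rho-h}$ with bound $C(h)$.*

*Proof.* It suffices to prove this with loss $Ch$ in place of $h$. In this proof $x=(y,\xi)$. Put $\rho_1=\rho-h$. Caccioppoli's inequality bounds $V$ in $H^1(B^+_{\rho_1})$ by $C/h$.

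Fix a unit vector $e\in\mathbb R^d$ and a real Lipschitz function $\chi$ vanishing outside $B_{\rho_1}$. For small real $w$, the function $V^w(x)=V(x+w\chi(x)e)$ solves the mixed problem with the same boundary data as $V$ and with matrix
$$\mathsf A_w=(\det J)\,J^{-1}\mathsf A(x+w\chi e)J^{-T},\qquad J=I+w\,e\otimes\nabla\chi .$$
By Lax–Milgram, $V^w\in H^1$ extends holomorphically to any domain of parameters $w$, containing $0$, on which $\mathsf A_w$ is holomorphic and $\operatorname{Re}\mathsf A_w$ is uniformly positive.

Suppose $\chi$ equals a constant $\chi_0$ near $(y_0,0)$. There $V^w$ is a linear solution for $\gamma(\cdot+w\chi_0e)$. Lemma 3 and Cauchy's estimates for $\gamma$ bound its coefficients. They are holomorphic in $w$, since (5) determines them successively as locally uniform limits. Thus they continue the function $w\mapsto V_\nu(y_0+w\chi_0e)$.

(i) Take $\chi=\frac1{10}\min\{(\rho_1-|x|)_+,\ \rho_1-h-|y_0|\}$ and $|w|<1$. Then $|J-I|\le\frac1{10}$, and $\chi$ is constant on $B_h((y_0,0))$. So for every $e$, the function $V_\nu(y_0+\tau e)$ extends to $|\tau|<(\rho-2h-|y_0|)/10$ with bound $Ch^{-C}$. By Cauchy's estimates and (L), the Taylor series at $y_0$ converges on the Lie ball of that radius. It is bounded by $Ch^{-C}$ if the radius is reduced by $h$. These extensions agree on overlaps, which are convex and contain real points. The bound in (5) follows by scaling Lemma 3.

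(ii) Let $y_0=\tau e$ with $\tau$ real, and let $\perp$ denote components orthogonal to $e$. Take
$$\chi=(1-h)\min\Big\{\Big(\sqrt{(\rho_1^2-(x\cdot e)^2)_+}-|x^\perp|-h\Big)_+,\ \sqrt{\rho_1^2-\tau^2}-2h\Big\},$$
for those $\tau$ for which the last entry is positive. Then $|\nabla^\perp\chi|\le1-h$ and $|\partial_e\chi|\le1/h$, and $\chi$ is constant near $(y_0,0)$.

Let $w=i\eta$ with $-1\le\eta\le1$. Then $y+w\chi e\in\overline{\mathbb L}_{\rho_1}$, because
$$\|y+w\chi e\|^2=(y\cdot e)^2+(|y^\perp|+|\eta|\chi)^2 .$$
Put $P=\eta\nabla\chi$. For real vectors $k$, direct computation gives
$$\operatorname{Re}\big[(\det J)J^{-1}J^{-T}k\cdot k\big]=\frac{1-|P^\perp|^2}{1+(P\cdot e)^2}(k\cdot e)^2+|k^\perp|^2\ge c(h)|k|^2 .$$
So for $\varepsilon(h)$ small, $\operatorname{Re}\mathsf A_w$ is uniformly positive for $w$ in a thin rectangle about $[-i,i]$.

The resulting extensions of $V_\nu(\tau e)$ to vertical rectangles agree on overlaps. They cover the disc of radius $\rho-Ch$. Apply Cauchy's estimates and (L) at $0$. ∎

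## 4. Half-integer and odd frequencies

Call a real function $\gamma$ a *$\delta$-axis over $B'_\rho$*, with constant $K\ge2$, if the following hold for $y\in B'_\rho$, $|s|,|t|\le2$ and $z=s-\gamma(y)+i|t|$:

* $|u|\le K(\delta+|z|)^\kappa$;
* when $t=0$ and $|z|\ge\delta$, we have $u=0$ if and only if $p(z)=0$.

This property persists when $\delta$ increases. We write $A\lesssim B$ for $A\le C|\log\delta|^CB$, and take $\delta$ small in terms of the implied constants. Fix
$$\theta=\frac1{50\kappa},\qquad\theta'=\frac\theta{4\kappa},\qquad\sigma=\frac{\theta'}{8\kappa}.$$

### 4.1. One step

Let $\gamma$ be as in Lemma 4(i) and a $\delta$-axis over $B'_{\rho+h}$, where $K\lesssim1$ and $1/h\lesssim1$. Put $v=u\circ\Psi$. Let $\chi_\delta(|\xi|)$ be a cutoff equal to $0$ for $|\xi|\le2\delta$ and to $1$ for $|\xi|\ge3\delta$. The *replacement* $V$ is the linear solution in $B_\rho^+$ equal to $\chi_\delta v$ on the spherical boundary.

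The function $\chi_\delta v$ satisfies the linear boundary conditions. Also $\mathcal L(\chi_\delta v)$ is supported in $\{2\delta\le|\xi|\le3\delta\}$, where it is $\lesssim\delta^{\kappa-2}$. The barrier $\phi=|\xi|^{-1/4}\cos(\frac13\arg\xi)$ is positive, satisfies the Neumann condition at $\arg\xi=0$, and has $\mathcal L\phi\le-c|\xi|^{-9/4}$. Hence
$$|V-v|\lesssim\delta^\kappa(\delta/|\xi|)^{1/4}.\tag{8}$$
By Lemma 4(i), in $B^+_{\rho-h}$,
$$\Big|v-\sum V_\nu\Big|\lesssim\delta^\kappa(\delta/|\xi|)^{1/4}+|\xi|^{\kappa+1/4}.\tag{9}$$

We measure homogeneous functions by their supremum on the unit half-circle. Let $a(y)$ and $a_-(y)$ be the coefficients of the orthogonal projections of $V_\kappa$ onto $p_\kappa$ and of $V_{\kappa-1}$ onto $p_{\kappa-1}$. On $B'_{\rho-3h/2}$ we have
$$|V_\nu|\lesssim\delta^{\kappa-\nu},\qquad|V_\kappa-ap|\lesssim\delta^{1/2}.\tag{10}$$
The first bound follows from (9) on $\delta\le|\xi|\le2\delta$, by linear independence of distinct powers. The $y$-derivatives of $V_\nu$ of any fixed order are $\lesssim1$. So interpolation gives $|\nabla_yV_{\kappa-1}|+|\nabla_y^2V_{\kappa-2}|\lesssim\delta^{1/2}$, and (6) gives the second bound.

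For numbers $\tilde a,\tilde\beta$, define
$$b_\nu(\tilde a,\tilde\beta)=V_\nu-\tilde a\binom{\kappa}{\kappa-\nu}(-\tilde\beta)^{\kappa-\nu}p_\nu .$$
These quantities measure the failure of $\sum V_\nu$ to be the expansion of $\tilde a\,p(\xi-\tilde\beta)$. Put $\beta=-a_-/(\kappa a)$.

The *model at $y_0$* with parameters $(\tilde a,\tilde\beta)$ is the exact solution
$$U(x)=\tilde a\,p\big((x-x_0)\cdot\mathbf n+i|t|\big),\qquad x_0=\Psi(y_0,\tilde\beta),\qquad\mathbf n=(-\nabla\gamma(y_0),1,0)/q(y_0).$$

**Lemma 5.** *Assume $\frac12\le a\le2$ on $B'_{\rho-2h}$, and let $y_0\in B'_{\rho-2h}$.*

(a) *The model with parameters $(a(y_0),0)$ satisfies $\sup_{B_\ell(x_0)}|u-U|\lesssim\ell^\kappa(\delta/\ell+\ell^{1/4})$ for $\delta\le\ell\le h/10$. Also $x_0\in Z(\delta^{1/6})$.*

(b) *If $\Psi(y_0,\beta_*)\in Z(\delta)$ with $|\beta_*|\le\delta$, then at $y_0$ we have $|\beta-\beta_*|\lesssim\delta^{1+\theta}$ and $|b_\nu(a,\beta)|\lesssim\delta^{\kappa-\nu+\theta}$.*

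(c) *Let $\tilde a\in[\frac12,2]$ and $\tilde\beta$ be real functions on $B'_{\rho-4h}$ with $C^2$ norms $\lesssim1$. Suppose $|b_\nu(\tilde a,\tilde\beta)|\lesssim\delta^{\kappa-\nu+\theta/2}$ there for all $\nu$. Then $\gamma+q\tilde\beta$ is a $\delta^{1+\sigma}$-axis over $B'_{\rho-5h}$, with constant $2^\kappa K$. The corresponding models satisfy $|u-U|\le\delta^{(1+\sigma)\kappa}$ in $B_{2\delta}(x_0)$.*

*Proof.* We begin with a general estimate. Suppose that near $y_0$ we have $\tilde a\in[\frac12,2]$, $|\nabla\tilde a|\lesssim1$, $|\tilde\beta|\lesssim\delta$, $|\nabla\tilde\beta|\lesssim\delta^{1/2}$, and $|b_\nu(\tilde a,\tilde\beta)|\le\epsilon_\nu$.

The binomial expansion of $p(\xi-\tilde\beta)$, truncated to positive $\nu$, has error $\lesssim\delta^\kappa(\delta/|\xi|)^{1/4}$. In $B_{2\ell}(x_0)$ we have $(x-x_0)\cdot\mathbf n=\xi_1-\tilde\beta(y_0)+O(\ell^2)$. Hence $|U-\tilde a(y)p(\xi-\tilde\beta(y))|\lesssim\ell^{\kappa+1/2}$ there. Combine these bounds with (9), and average the subharmonic function $|u-U|$:
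$$\sup_{B_\ell(x_0)}|u-U|\lesssim\sum\epsilon_\nu\ell^\nu+\delta^\kappa(\delta/\ell)^{1/4}+\ell^{\kappa+1/4}.\tag{11}$$

(a) The estimate follows from (10) and (11). At $\ell_1=\delta^{4/5}$ the relative error is $\lesssim\delta^{1/5}$. Models have zero Weiss energy. So Caccioppoli's inequality for $u-U$ gives $|W(x_0,\ell_1/2)|\lesssim\delta^{1/5}$. Now use monotonicity of $W$.

(b) Let $U_*$ be the model with parameters $(a(y_0),\beta_*)$, and let $x_*$ be its centre. It approximates $u$ at scale $\ell_1$ with the same relative error. Thus
$$-\delta\le W(x_*,\delta)\le W(x_*,\ell_1/2)\lesssim\delta^{1/5}.$$
By (S3) and Cauchy–Schwarz, $u_{x_*,r}$ varies by $\lesssim\delta^{1/10}$ in $L^2(\partial B_1)$ for $\delta\le r\le\ell_1/2$. Hence $|u-U_*|\lesssim\delta^{1/10}r^\kappa$ on $B_{r/2}(x_*)$ for these $r$.

On the slice $y=y_0$ we have $U_*=a\,p(\xi-\beta_*)$. Put $\ell_2=\delta^{1-4\theta}$. For $\ell_2\le|\xi|\le2\ell_2$, (9) gives
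$$\Big|\sum b_\nu(a,\beta_*)(\xi)\Big|\lesssim\delta^{1/10}\ell_2^\kappa+\delta^{\kappa+\theta}+\ell_2^{\kappa+1/4}\lesssim\delta^{\kappa+\theta}.$$
So $|b_\nu(a,\beta_*)|\lesssim\delta^{\kappa-\nu+\theta}$. The case $\nu=\kappa-1$ gives the bound on $\beta-\beta_*$, which allows us to replace $\beta_*$ by $\beta$.

(c) The case $\nu=\kappa-1$ and (10) give $|\tilde\beta|\lesssim\delta$. Interpolation gives $|\nabla\tilde\beta|\lesssim\delta^{1/2}$. Put $\delta'=\delta^{1+\sigma}$. At $\ell_3=\delta^{1-\theta'}$, the right side of (11) is $\lesssim\delta^{\kappa+\theta'/4}$, and hence is $o(\delta'^\kappa)$.

This gives the growth bound on the slice $y=y_0$ within distance $\ell_3/2$ of $x_0$. Consider a point of $X$ on this slice at distance $\ell\in[\delta',\ell_3/2]$ from $x_0$. There either $U\ge c\ell^\kappa$ or $-\partial_tU\ge c\ell^{\kappa-1}$. By (S1), $u>0$ in the first case. In the second, $\partial_tu<0$, so $u=0$.

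At distances beyond $\ell_3/2$, both required properties are inherited from $\gamma$, since $\ell_3\gg\delta+|q\tilde\beta|$. ∎

### 4.2. Newton iteration

Let $\delta_{j+1}=\delta_j^{1+\sigma}$. A *stage $j$* is a holomorphic function $\gamma_j$ on $\mathbb D_{R_j}$ such that:

* $\gamma_j$ is a $\delta_j$-axis over $B'_{R_j}$ with constant $2^{\kappa j+1}$;
* every point of $Z(\delta_j)$ over $B'_{R_j}$ satisfies $|s-\gamma_j(y)|\le\delta_j$.

Say that $u$ is *$\delta_0$-close* if $|u-p|\le\delta_0^\kappa$ in $B_4$ and $\gamma_0=0$ is a stage $0$.

For each small $\delta_0$, every solution sufficiently near $p$ in $B_4$ is $\delta_0$-close. This follows from (S1), since for $p$ and $|s|\ge\delta_0$, scaling and monotonicity give $W(x,\delta_0)\le\max_\pm W((0,\pm1,0),1)<0$.

**Lemma 6.** *Let $u$ be $\delta_0$-close with $\delta_0$ small. One can pass successively from stage $j$ to stage $j+1$ as long as*
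$$\text{there is a point of }Z(\delta_j)\text{ over every }y\in B'_{R_j-5h_j}.\tag{12}$$
*At each stage reached, §4.1 applies with $\rho=R_j-h_j$ and $h=h_j$. Write $a^j$ for its amplitude $a$. Then*
$$\|\gamma_j\|_{C^3(\mathbb D_{R_j})}+\sup_{B'_{R_j-3h_j}}|a^j-1|\to0\quad\text{as }\delta_0\to0,\text{ uniformly in }j.$$
*On real points, $|\gamma_{j+1}-\gamma_j|\lesssim\delta_j$. If the iteration never stops, $\gamma_j$ converges uniformly on $\mathbb D_{3/4}$.*

*Proof.* Since $|\log\delta_j|\ge(1+\sigma)^j$, we have $2^{\kappa j}+1/h_j\lesssim1$ uniformly in $j$.

For $j\ge1$, evaluate $u$ at $(y,\gamma_j(y),\delta_{j-1})$ in two ways: by Lemma 5(c) at the previous stage, and by (9)–(10) at the present stage. Since $p(i)\ne0$, we obtain $|a^j-a^{j-1}|\lesssim\delta_{j-1}^\sigma$. Likewise, evaluating at height $\delta_0^{4/5}$ gives $|a^0-1|\lesssim\delta_0^{1/5}$. Also $|a^j_-|\lesssim\delta_j$.

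These bounds hold on $B'_{R_j-3h_j}$. The same functions are holomorphic and $\lesssim1$ on $\mathbb D_{R_j-3h_j}$. Apply (T) on the discs $y+\tau e$, and then (L). With $a^{-1}=1$, this gives
$$|a^j-a^{j-1}|+|a^j_-|\lesssim\delta_j^{ch_j}\quad\text{on }\mathbb D_{R_j-4h_j}.$$
For every $C$, the sum $\sum_j|\log\delta_j|^C\delta_j^{ch_j}$ tends to zero with $\delta_0$. So $a^j$ stays near $1$, and the functions $\gamma_{j+1}=\gamma_j+q_j\beta^j$ satisfy the stated bounds.

If (12) holds, Lemma 5(b) applies at every $y\in B'_{R_j-5h_j}$. Parts (b) and (c) then show that $\gamma_{j+1}$ is a stage $j+1$. ∎

### 4.3. The three-ball inequality

**Lemma 7.** *Let $d-1<\alpha\le d$ and $C_0=2\cdot8^d$. There are $\rho_0,c>0$ such that for every $M\ge2$ there is $\varepsilon>0$ with the following property. Suppose $|u-p|\le\varepsilon$ in $B_{80}$, $L\ge1/\varepsilon$, and:*

(i) *over every $y\in B'_{20}$ there is a point of $Z(e^{-L/M})$;*

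(ii) *$Z(e^{-L})\cap B_{\rho_0/2}$ carries a probability measure $\mathfrak m$ with $\mathfrak m(B_r(x))\le C_0(r/\rho_0)^\alpha$ for all $x,r$.*

*Then over every $y\in B'_{1/2}$ there is a point of $Z(e^{-cL})$ with $|s|\le\rho_0/16$.*

*Proof.* Choose $\eta<1/(2\kappa+2)$ such that $(1-\eta)(\kappa+\frac34\theta)>\kappa+\frac12\theta$. Choose $\rho_0$ small enough for Lemma 1, with this $\eta$ and a dimensional multiple of $C_0$. Put $\lambda_*=1/\log(1/\rho_0)$.

Fix $M$. It suffices to prove the conclusion eventually along any sequence with $u\to p$ and $L\to\infty$. We suppress the index of the sequence. For $\lambda>0$ put $\delta(\rho)=\rho^{\lambda L}$, and consider the following assertion.

> **H($\lambda$).** There are holomorphic functions $\gamma$, eventually defined and tending to zero on each compact subset of $\mathbb L_1$. For each fixed $\rho\in[\rho_0,1)$, eventually $\gamma$ is a $\delta(\rho)$-axis over a fixed neighbourhood of $\overline{B'_\rho}$, with constant at most $L^C$. Eventually $|s-\gamma(y)|\le\delta(\rho_0)$ on $\operatorname{supp}\mathfrak m$.

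*Starting the induction.* Apply Lemma 6 to $u_{0,20}$, with $\delta_0\to0$ slowly. By (i), we reach the first $j$ with $\delta_j<e^{-L/M}$. Since $\delta_j\ge e^{-L}$, the support of $\mathfrak m$ lies in $Z(\delta_j)$. Scaling back gives H($\lambda_*/2M$).

*The inductive step.* We show that H($\lambda$) implies H($(1+\sigma/2)\lambda$) if $\lambda\le\lambda_*$. Let $V^\rho$ be the replacement at radius $\rho$ with $\delta=\delta(\rho)$, and put $N=(\kappa+\frac14)\lambda L$.

For fixed $\rho_1<\rho_2$, the difference $V^{\rho_1}-V^{\rho_2}$ is a linear solution in $B^+_{\rho_1}$. By (8), its $L^2$ norm is $\lesssim\rho_2^N$. Write $[g]_l$ for the supremum on $\mathbb L_1$ of the degree-$l$ Taylor term of $g$. For each fixed $h$, Lemma 4(ii) gives
$$[V_\nu^{\rho_1}-V_\nu^{\rho_2}]_l\lesssim\rho_2^N\big((1-h)\rho_1\big)^{-l},\qquad[V_\nu^{1-h}]_l\le C(1-2h)^{-l}.$$
Sum these bounds along a finite chain of radii with ratios at most $1+h$. For $l\le N$, use a chain from $\rho_0$ to $\rho$. For $l>N$, use a chain from $\rho$ to $1-h$.

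Let $P_\nu$ be the Taylor polynomial of $V_\nu^{\rho_0}$ of degree $\lfloor N\rfloor$. We obtain, for all $l$,
$$[V_\nu^\rho-P_\nu]_l\,\big((1-2h)\rho\big)^l\lesssim(1+Ch)^N\rho^N .$$
Since $h$ is arbitrary, eventually
$$|V_\nu^\rho-P_\nu|\le\delta(\rho)^{\kappa+1/8}\quad\text{on each compact subset of }\mathbb L_\rho.\tag{13}$$

By (8), $V^\rho\to p$. By (5) and Lemma 4(ii), its coefficients converge to those of $p$, locally uniformly in $\mathbb L_\rho$. So $P_\kappa\to p$ and the other $P_\nu$ tend to zero, locally uniformly in $\mathbb L_1$.

Form $\tilde a,\tilde\beta$ from $(P_\nu)$ as $a,\beta$ were formed from $(V_\nu)$, and set
$$g_\nu=P_\nu-\tilde a\binom{\kappa}{\kappa-\nu}(-\tilde\beta)^{\kappa-\nu}p_\nu .$$
The functions $\tilde a-1$, $\tilde\beta$ and $g_\nu$ are holomorphic and tend to zero on compact subsets of $\mathbb L_1$.

Since $\lambda\le\lambda_*$, we have $\operatorname{supp}\mathfrak m\subset Z(\delta(\rho_0))$. By Lemma 5(b) and (13), on $\operatorname{supp}\mathfrak m$,
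$$|g_\nu(y)|\le\delta(\rho_0)^{\kappa-\nu+3\theta/4},\qquad|s-(\gamma+q\tilde\beta)(y)|\le\delta(\rho_0)^{1+\sigma}.$$
The measure $\mathfrak m$ lies within $\delta(\rho_0)$ of the graph of $\gamma$. So its projection to $\mathbb R^d$ satisfies the bound in (ii), up to a factor $3^d$, for $r\ge\delta(\rho_0)$.

Apply Lemma 1 to the components of $g_\nu$ on $\mathbb L_R$, with $R$ close to $1$. For each fixed $\rho\in[\rho_0,1)$ it gives, eventually,
$$|g_\nu|\le\delta(\rho)^{\kappa-\nu+\theta/2}\quad\text{on }B'_\rho .$$
By (13) and Lemma 5(c), $\gamma+q\tilde\beta$ is eventually a $\delta(\rho)^{1+\sigma}$-axis over every fixed smaller ball. Using this with radii slightly larger than a given $\rho$ proves H($(1+\sigma/2)\lambda$).

*Conclusion.* After finitely many steps we have H($\lambda_*$). Lemma 5(a) at $\rho=3/4$ gives the result with $c=\frac16\lambda_*\log\frac43$. ∎

### 4.4. Rigidity

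**Proposition 8.** *Let $d-1<\alpha'\le d$ and $C_1>0$. Suppose that $\Gamma_\kappa\cap B_{1/4}$ carries a probability measure $\mathfrak m$ with $\mathfrak m(B_r(x))\le C_1r^{\alpha'}$ for all $x,r$. Suppose also that $u$ is sufficiently close to $p$ in $B_4$, depending on $n,\kappa,\alpha',C_1$.*

*Then $\kappa$ is a half-integer. Over $B'_{3/4}$, the contact set is $\{s\le\gamma(y)\}$ with $\gamma$ real analytic, and every point of the graph has frequency $\kappa$.*

*Proof.* We show that (12) holds at every stage reached. Write $\delta=\delta_j$ and $\gamma=\gamma_j$. Fix $\alpha\in(d-1,\alpha')$ and $\tau=(\alpha'-\alpha)/(200n)$.

Among balls $B_\varrho(x)$ with $x\in\operatorname{supp}\mathfrak m$ and $\varrho\le\delta^\tau$, choose one maximizing $\varrho^{-\alpha}\mathfrak m(B_\varrho(x))$ up to a factor $2$. Let its centre lie over $y_0$. The supremum is at least $c\delta^{\tau n}$, so $\varrho\ge\delta^{1/100}$ when $\delta_0$ is small. The normalized restriction of $\mathfrak m$ to this ball gives mass at most $2(2\ell/\varrho)^\alpha$ to every ball of radius $\ell$.

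Put $r=4\varrho/\rho_0$ and $x_y=(y,\gamma(y),0)$. For $y\in B'_{R_j-4h_j}$, let $F(y)$ be the supremum of those $L$ such that over every $y'\in B'_{\rho_0r/4}(y)$ there is a point of $Z(e^{-L})$ with $|s-\gamma(y')|\le\rho_0r/8$.

By Lemma 5(a), $F\ge\frac16\log(1/\delta)$. In particular, rescaling by $r$ changes the relevant levels $L$ by less than a factor $2$. By Lemmas 5(a) and 6, $u_{x_y,r}\to p$ in $B_{80}$ as $\delta_0\to0$, uniformly in $j$ and $y$.

Apply Lemma 7 to $u_{x_y,r}$. For hypothesis (ii), lift normalized Lebesgue measure on $B'_{\rho_0r/4}(y)$ to the lowest admissible points. This gives (4), with $c$ independent of $M$, provided $\delta_0$ is small in terms of $M$.

At $y=y_0$ we may use the restriction of $\mathfrak m$ instead. It lies in $Z(e^{-L})$ for every $L$, and within $\delta$ of the graph. So the entry $F(y_0)$ can be deleted.

Take $M$ from Lemma 2. On $B'_{R_j-5h_j}$ we obtain
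$$F\ge C^{-1}e^{h_j/r}\log(1/\delta)>\log(1/\delta),$$
since $h_j/r\to\infty$ uniformly in $j$ as $\delta_0\to0$. This proves (12).

Thus $\gamma_j$ converges to a holomorphic function $\gamma$. Off its graph, $u(y,s,0)=0$ exactly when $p(s-\gamma(y))=0$. If $\kappa$ were odd, there would be no free boundary in $B_{1/4}$, a contradiction. Finally, at each graph point Lemma 5(a) gives $\sup_{B_\ell}|u|\asymp\ell^\kappa$ along $\ell=\delta_j^{4/5}$. So the frequency there is $\kappa$. ∎

## 5. Even frequencies and the classical problem

We treat two cases together: (1) with $\kappa$ even and $f=0$, and (3) with $\kappa=2$ and $p=s^2$. In both, $p|_X=s^\kappa$ and
$$\Delta u=f-\mu,\qquad\mu\ge0,\qquad\operatorname{supp}\mu\subset X\cap\{u=0\}.$$
Let $E=c_n|x|^{2-n}$ be the fundamental solution of $-\Delta$. In this section put
$$V^\rho=u-E*(\mu|_{B_\rho}).$$
Then $\Delta V^\rho=f$ in $B_\rho$, and $V^\rho\le u$.

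Call $u$ *$\varepsilon$-flat* if $\|u-p\|_{L^1(B_1)}+\mu(B_1)\le\varepsilon$ and $f-\Delta p=\Delta\varphi$, where $\varphi$ is holomorphic with $|\varphi|\le\varepsilon$ on $\mathbb L_1\subset\mathbb C^n$. Then for fixed $\rho$, we have $V^\rho-p=O(\varepsilon)$ on compact subsets of $\mathbb L_\rho$.

For $V$ close to $p$, define $\gamma_V$ by the implicit function theorem, and then $b_V$, through
$$\partial_s^{\kappa-1}V(y,\gamma_V(y),0)=0,\qquad b_V(y)=\big(\partial_s^jV(y,\gamma_V(y),0)\big)_{0\le j\le\kappa-2}.$$
Both are holomorphic if $V$ is, and depend on $V$ in a locally Lipschitz way. Taylor's formula gives
$$V(y,s,0)\le0\quad\Longrightarrow\quad|s-\gamma_V(y)|^\kappa\le C|b_V(y)|.\tag{14}$$
Define the *defect*
$$\operatorname{def}(u)=\mu(B_1)+\sup_{B'_{1/2}}|b_{V^1}|,\qquad\operatorname{def}(x,r)=\operatorname{def}(u_{x,r}).$$
Changing the set on which $\mu$ is restricted changes $V$ by a potential. On the common domain this potential is harmonic, with $L^1$ norm controlled by its mass. We use this to compare defects of overlapping flat balls.

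### 5.1. A positive kernel

The proof of the next lemma uses the contour method of Flajolet and Odlyzko [FO]. Below, $d\omega$ is the normalized measure on $S^{d-1}$, and squares of complex vectors are bilinear.

**Lemma 9.** *Let $2\lambda\in\{d-1,d\}$ and $h>0$. There are $\varepsilon,c>0$ with the following property. Let $\gamma$ be holomorphic on $\mathbb L_{1+h}$ and real on real points, with $|\nabla\gamma|\le\varepsilon$. Let $e\in S^{d-1}$, let $k$ be a large even integer, and let $s\in\mathbb R$ satisfy $|s-\gamma(e)|\le\varepsilon/k$. Then the coefficient of $\tau^k$ in*
$$G(\tau)=\int_{S^{d-1}}\big[(\tau\omega-e)^2+(\gamma(\tau\omega)-s)^2\big]^{-\lambda}d\omega$$
*is at least $ck^{2\lambda-d}$.*

*Proof.* For $\gamma=0$ and $s=0$ the integral is $G_0(\tau)={}_2F_1(\lambda,\lambda-\frac d2+1;\frac d2;\tau^2)$. Its $k$-th coefficient is at least $c_0k^{2\lambda-d}$. We estimate the coefficient of $G-G_0$.

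Write $\omega=e\cos\vartheta+\omega'\sin\vartheta$ with $\omega'\perp e$, so that $d\omega=c\sin^{d-2}\vartheta\,d\vartheta\,d\omega'$. For small $\tau$, deform the contour to $\vartheta=\phi-ia\sin\phi$, $0\le\phi\le\pi$, where $a=a(h)>0$ is small. We have
$$(\tau\omega-e)^2=(\tau-e^{i\vartheta})(\tau-e^{-i\vartheta}),$$
and the roots trace the closed curve $\exp(a\sin\phi+i\phi)$, $|\phi|\le\pi$.

Choose $c_1\ll a^2$. Let $\Omega$ be the disc $|\tau|<1+c_1$ with the sectors $|\arg(\pm\tau-1)|\le\frac\pi2-c_1$ and the discs $|\tau\mp1|\le\frac1{2k}$ removed. Points $\tau\in\Omega$ in the closed first quadrant lie inside the curve. With $D=|\tau-1|+\phi$, they satisfy
$$|\tau-e^{\pm i\vartheta}|\ge cD,\qquad|\tau\omega-e|\le CD,\qquad\|\tau\omega\|\le(1+c_1)e^a<1+h .$$
Thus $|\gamma(\tau\omega)-s|\le C\varepsilon D$, and the bracket equals $(\tau\omega-e)^2(1+O(\varepsilon^2))$. So $G$ continues to these $\tau$, and
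$$|(G-G_0)'(\tau)|\le C\varepsilon^2\int_0^\pi\frac{\phi^{d-2}\,d\phi}{(|\tau-1|+\phi)^{2\lambda+1}}\le C\varepsilon^2|\tau-1|^{d-2-2\lambda}.$$

Since $G$ is even and real, reflection continues it to all of $\Omega$. Apply Cauchy's formula on a contour just inside $\partial\Omega$. On its straight parts, $|\tau|\ge1+c|\tau\mp1|$. Therefore the coefficient of $\tau^{k-1}$ in $(G-G_0)'$ is $O(\varepsilon^2k^{2\lambda-d+1})$. Divide by $k$ and take $\varepsilon$ small. ∎

### 5.2. One step

**Lemma 10.** *There is $\rho_*>0$ such that for each small $h>0$ there are $\varepsilon,K_0$ with the following property. Let $0<\rho_0\le\rho_*$ and $K\ge K_0$. Suppose that $u$ and $u_{0,\rho_0}$ are $\varepsilon$-flat, and that*
$$\mu(B_\rho)\le\rho^K\quad(\rho_0\le\rho\le1),\qquad\operatorname{def}(0,\rho_0)\le\rho_0^{4K}.$$
*Then $\operatorname{def}(0,\frac23)\le e^{-K/10}$. Moreover, with $R=1-8h$, the measure $\mu'$ of $u_{0,R}$ satisfies $\mu'(B_\rho)\le\rho^{3K/2}$ for $\rho_0/R\le\rho\le1$.*

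*Proof.* Let $N=\lfloor K\rfloor-n$. Let $P$ be $V^1$ plus the degree-$N$ Taylor polynomial at $0$ of $E*(\mu|_{B_1\setminus B_{\rho_0}})$.

By (L), the degree-$l$ term of $E(\zeta-x)$ is bounded by $C(l+1)^n\|\zeta\|^l|x|^{2-n-l}$. Also $\int_{B_1\setminus B_{\rho_0}}|x|^{2-n-N}d\mu\le CK$. The difference $V^\rho-P$ consists of the terms with $l>N$ from $|x|\ge\rho$, minus the terms with $l\le N$ from $\rho_0\le|x|<\rho$. Hence
$$|V^\rho-P|\le C_hK\rho^N\quad\text{on }\overline{\mathbb L}_{(1-h)\rho},\qquad\rho_0\le\rho\le1.\tag{15}$$
Taking $\rho=1-h$ shows that $P$ is close to $p$ on $\mathbb L_{1-2h}$. So $\gamma=\gamma_P$, its gradient, and $b_P$ are holomorphic and small on $\mathbb L_{1-3h}\subset\mathbb C^d$.

Taking $\rho=\rho_0$ gives
$$|\gamma-\gamma_{V^{\rho_0}}|+|b_P-b_{V^{\rho_0}}|\le\rho_0^{0.95K}\quad\text{on }\mathbb L_{\rho_0/2}.$$
This has two consequences. First, apply (T) to $b_{V^{\rho_0}}$ and use Taylor's formula in $s$. Since $\kappa\ge2$,
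$$|V^{\rho_0}(\tau\omega,\gamma(\tau\omega),0)|\le C\rho_0^{1.9K}\qquad(|\tau|\le\rho_0/8,\ \omega\in S^{d-1}).\tag{16}$$
Second, Lemma 1 with Lebesgue measure on $B'_{\rho_0/2}$ and $\eta=\frac14$ gives
$$\sup_{B'_\rho}|b_P|\le\big(\rho/(1-3h)\big)^{K/2}\qquad(\rho_0\le\rho<1-3h).\tag{17}$$
The bound on $\operatorname{def}(0,\frac23)$ follows from (15) and (17).

Let $x=(y,s,0)\in\operatorname{supp}\mu$ with $\rho_0\le|x|\le1-4h$. For $\rho=|x|/(1-h)$ we have $V^\rho(x)\le u(x)=0$. By (15), (17) and Taylor's formula,
$$|s-\gamma(y)|^\kappa\le C\big(|x|/(1-3h)\big)^{K/2}.$$
So $|s-\gamma(y)|\le|x|/K^2$ for large $K$. Since $|\gamma(0)|\ll\rho_0$, we also have $|y|\ge|x|/2$.

Let $k$ be an even integer nearest to $1.6K$. Let $\Theta(g)$ be the coefficient of $\tau^k$ in $\int g(\tau\omega,\gamma(\tau\omega),0)\,d\omega$. Lemma 9, scaled by $|y|$ and with $2\lambda=n-2$, gives
$$\Theta(E(\cdot-x))\ge ck^{-1}|x|^{-k}.$$
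Integrate against the positive measure $\mu$, and use (16) and Cauchy's estimates:
$$\frac ck\int_{B_{1-4h}\setminus B_{\rho_0}}|x|^{-k}d\mu\le\Theta(V^{\rho_0})-\Theta(V^{1-4h})\le C\rho_0^{1.9K}(8/\rho_0)^k+C(1-6h)^{-k}.$$
For $\rho_*$ small, the first term on the right is bounded. Hence, for $\rho\le1-4h$,
$$\mu(B_\rho)\le\rho_0^{4K}+C_hk\big(\rho/(1-6h)\big)^k .$$
Rescaling by $R=1-8h$ proves the lemma for large $K$. ∎

Now fix $\rho_0=\rho_*/2$. Lemma 10 yields a three-ball inequality. There is $c>0$ such that, for every $M\ge4$, if $u$ and $u_{0,\rho_0}$ are flat enough and $L$ is large enough in terms of $M$, then
$$\mu(B_1)\le e^{-L/M},\quad\operatorname{def}(0,\rho_0)\le e^{-L}\qquad\Longrightarrow\qquad\operatorname{def}(0,\tfrac12)\le e^{-cL}.\tag{18}$$
To see this, start from $K=L/(M\log(1/\rho_0))$ and iterate Lemma 10 while $K\le L/(4\log(1/\rho_0))$. The number of steps depends only on $M$, so $h$ can be chosen to keep the final radius above $0.9$. In the last application, $K\ge L/(6\log(1/\rho_0))$.

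### 5.3. Strong unique continuation

**Proposition 11.** *Suppose that $u(0)=0$, that $u_{0,r}$ is $o(1)$-flat as $r\to0$, and that $\operatorname{def}(0,r)=O(r^N)$ for every $N$. Then near $0$ we have $\mu=0$ and $u|_X=(s-\gamma(y))^\kappa A(y,s)$, with $\gamma$ and $A>0$ real analytic.*

*Proof.* Put $\ell(r)=-\log\operatorname{def}(0,r)$.

*Step 1: $\ell(r)$ grows faster than every power of $1/r$.* Fix $h$. For small $r_1$, the measure of $u_{0,r_1}$ satisfies $\mu(B_\rho)\le\rho^{K_0}$ for all $\rho\le1$. For every $K$, the defect hypothesis of Lemma 10 holds at all sufficiently small inner radii. So the lemma can be iterated indefinitely, and
$$\ell\big(\tfrac23(1-8h)^kr_1\big)\ge c(3/2)^k .$$
Since $h$ is arbitrary, the claim follows.

*Step 2: for every large $M$, we have $\ell(r/2)\ge cM\ell(r)$ for all small $r$.* Suppose this fails at some $r$ small enough for (18) to apply at all smaller scales. Then (18) gives $\ell(\rho_0r)\le\ell(r/2)/c<\infty$. For $r'=2\rho_0r$ and $M>2/c^2$, it follows that
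$$\ell(r'/2)\le\ell(r/2)/c<cM\ell(r'),$$
because $\ell(r/2)\le2\ell(r')$. So the inequality also fails at $r'$. Iteration gives $\ell((2\rho_0)^kr/2)\le c^{-k}\ell(r/2)$, contradicting Step 1.

*Step 3: propagation.* Take $M$ large enough for the application of Lemma 2 below. Then choose $\delta_0$ small, and rescale so that Step 2 holds for $r\le1$ and $u_{0,r}$ is very flat for all $r\le2$.

Let $Q_R=\{|y|<R,\ |(s,t)|<R\}$ and $V_j=u-E*(\mu|_{Q_{R_j}})$. Now put $\delta_{j+1}=\delta_j^2$. We prove by induction that
$$\mu(Q_{R_j})+\sup_{B'_{R_j-2h_j}}|b_{V_j}|\le\delta_j.\tag{19}$$
The case $j=0$ holds by flatness. Assume (19) up to $j$.

For $i<j$, the $C^{\kappa+1}$ norm of $V_{i+1}-V_i$ on $Q_{R_{i+1}-h_{i+1}}$ is at most $Ch_{i+1}^{-C}\delta_i$. Thus $V_j$ is close to $p$ in $C^{\kappa+1}(Q_{R_j-h_j})$, uniformly in $j$. By (14), the origin and $\operatorname{supp}\mu\cap Q_{R_j-2h_j}$ lie within $C\delta_j^{1/\kappa}$ of the graph of $\gamma_{V_j}$.

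Let $r=\delta_j^\tau$ with $\tau=\tau(n,\kappa)$ small. For $y\in B'_{R_j-3h_j}$, let $x_y$ be the graph point over $y$, except that $x_0=0$. By (19) and interpolation, all derivatives of $V_j|_X$ of order less than $\kappa$ are $O(\delta_j^{1/\kappa})$ at $x_y$. In the thin case, evenness and harmonicity give the same bound for derivatives involving $t$. Hence $u_{x_y,r}$ and $u_{x_y,\rho_0r}$ are as flat as we wish, and
$$F(y):=-\log\operatorname{def}(x_y,\rho_0r)\ge\tfrac12\log(1/\delta_j).$$

Covering the graph in $B_r(x_y)$ by boundedly many small balls gives
$$\operatorname{def}(x_y,r)\le C\exp\Big(-\inf_{B'_{20r}(y)}F\Big).$$
Conversely, $e^{-F(y')}\le C\operatorname{def}(x_y,r/2)$ for $|y'-y|\le r/8$. So (18) gives (4), with a constant independent of $M$. Step 2 gives the stronger inequality at $y_0=0$.

By Lemma 2, $F\ge10\log(1/\delta_j)$ on $B'_{R_j-4h_j}$. Summing over a cover by $O(r^{-d})$ small balls gives $\mu(Q_{R_{j+1}})\le\delta_j^9$. Comparing $V_{j+1}$ with the functions $V$ of those balls gives $|b_{V_{j+1}}|\le Cr^{-C}\delta_j^9$. This proves (19) for $j+1$.

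Letting $j\to\infty$, we find that $\mu=0$ and $b_u=0$ near $0$. ∎

## 6. Proofs of Theorems A and B

Let $S$ be the set of free boundary points with no neighbourhood of the asserted kind. It is relatively closed. Suppose that $\dim_{\mathcal H}S>\alpha'$ for some $\alpha'\in(d-1,d)$.

In Theorem A, by [FoS], there are $\kappa$ as in (2) and a compact set $A\subset S\cap\Gamma_\kappa$ with $\mathcal H^{\alpha'}(A)>0$.

In Theorem B, $S$ consists of singular points, by [C, KN]. We use [FZ, Theorem 1.1]: outside a set of dimension at most $n-2$, each singular point $x$ has, for every $k$, an expansion
$$u(x+v)=P_k(v)+O(|v|^{k+1}),\tag{20}$$
where $P_k$ is a polynomial of degree at most $k$ and $\Delta P_k$ is the Taylor polynomial of $f$ at $x$ of degree $k-2$. Choose a compact set $A\subset S$ of such points with $\mathcal H^{\alpha'}(A)>0$.

In either case, take as origin a point of $A$ with positive upper density for the Hausdorff content $\mathcal H^{\alpha'}_\infty$. Frostman's lemma gives dyadic radii $r_i\to0$ and probability measures $\mathfrak m_i$ on $r_i^{-1}A\cap B_{1/4}$ with $\mathfrak m_i(B_r(x))\le C_1r^{\alpha'}$. Let $A_\infty$ be the support of a weak limit. Then
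$$\dim_{\mathcal H}A_\infty>d-1.\tag{21}$$
We show that $0\notin S$, which is a contradiction.

### The classical problem

The nonzero polynomial $P_2\ge0$ vanishes on $A_\infty$. By (21), we may normalize it to be $s^2$. By (20), $\mu(B_r)=O(r^N)$ for every $N$.

Near $0$, the function $b_{P_k}(y)=\min_sP_k(y,s)$ is analytic, the minimum being taken over small $s$. Since $u\ge0$ and $u=0$ on $A$, it is $O(r^{k+1})$ on the projection of $A\cap B_r$. If it had a nonzero Taylor term of degree at most $k$, the lowest such term would vanish on $A_\infty\subset\mathbb R^d$. This contradicts (21).

Thus $b_{P_k}=O(|y|^{k+1})$. Interior estimates for $V^r-P_k$ give $\operatorname{def}(0,r)=O(r^{k-1})$. As $k$ is arbitrary, Proposition 11 shows that $0\notin S$. This proves Theorem B. ∎

### The thin problem

By (S2) and (21), a normalized blow-up along $r_i$ is invariant in $d$ directions. We may therefore assume that it is $p$. If $\kappa$ is a half-integer or odd, Proposition 8 gives the contradiction.

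Let $\kappa$ be even. We use two results of [GP]. First, after normalization, $u=p+o(|x|^\kappa)$. Second, Monneau's formula says that $\|u_{x,r}-p\|_{L^2(\partial B_1)}$ is nondecreasing in $r$ for each $x\in\Gamma_\kappa$.

For a polynomial $g$ on $X$, let $U_g$ be the even harmonic polynomial with trace $g^\kappa$. It solves (1), and $b_{U_g}=0$ when $g$ is near $s$. This ansatz is modelled on [FRS, FZ], and the capacity argument below follows [FiS, FJ].

Let $|w|_r$ be the root mean square of $w$ on $B_r$. Fix $N\ge1$ and put
$$D(r)=\min_{\deg g\le N}|u-U_g|_r .$$
After rescaling and a choice of sign, the minimizers tend to $s$. Interior estimates give $\operatorname{def}(0,r)\le Cr^{-\kappa}D(2r)$. By Proposition 11, it remains to prove that $D(r)=O(r^N)$. We may assume $D(r)>0$ for all $r$.

*Compactness.* Suppose that solutions $u_i$ tend to $p$, and that $w_i=(u_i-U_{g_i})/\epsilon_i$ is bounded in $L^2(B_1)$. By (S1), $w_i$ is locally bounded in $H^1$. Its limits are harmonic off $\{s=t=0\}$. This set has zero capacity, so the limits are harmonic in $B_1$.

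*Three circles.* Let $\phi(\rho)^2=\sum_lc_l\rho^{2l}\not\equiv0$ with $c_l\ge0$, and let $\lambda\notin\mathbb Z$. By Cauchy–Schwarz and its equality case,
$$\phi(1)\le2^\lambda\phi(\tfrac12)\quad\Longrightarrow\quad\phi(\tfrac12)<2^\lambda\phi(\tfrac14).\tag{22}$$

The differential of $g\mapsto U_g$ at $s$ is injective. Its image $\mathcal T$ consists of the even harmonic polynomials with trace $s^{\kappa-1}g$, $\deg g\le N$.

Consider radii $r\to0$ with $D(r)\le CD(r/2)$. The rescaled differences between $u$ and its best approximations, divided by $D(r/2)$, subconverge to an even harmonic function $H$. Linearizing $g\mapsto U_g$ gives
$$\frac{D(\rho r)}{D(r/2)}\to\phi(\rho):=\min_{P\in\mathcal T}|H-P|_\rho\quad(\rho<1),\qquad\phi(1)\le\liminf\frac{D(r)}{D(r/2)} .$$
Since $\mathcal T$ is spanned by homogeneous polynomials, $\phi$ has the form required in (22).

Take $\lambda=N+\frac12$. By compactness, for small $r$, the inequality $D(r)\le2^\lambda D(r/2)$ implies the same inequality at $r/2$. So either it fails at all small dyadic radii, in which case $D(r)=O(r^\lambda)$ and we are done, or it holds at all of them.

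Suppose it holds at all of them. Take the limit along the radii $r_i$ chosen above. Writing $u_i=u_{0,r_i}$, we have $(u_i-U_{g_i})/\epsilon_i\to H$, and
$$\phi(\rho)\ge c\rho^\lambda\quad\text{for dyadic }\rho\le\tfrac12.\tag{23}$$

Let $x_*\in A_\infty\subset\{s=t=0\}$. Choose $x_i\in\operatorname{supp}\mathfrak m_i$ with $x_i\to x_*$. Put $c_i=g_i(x_i)\to0$ and
$$w_i=\frac{u_i-U_{g_i-c_i}}{\epsilon_i+|c_i|}.$$
Along a subsequence,
$$w_i\to aH+b\kappa\operatorname{Re}(s+it)^{\kappa-1},\qquad a\ge0,\quad a+|b|=1 .$$

Each $w_i$ is $O(|x-x_i|^\kappa)$. By Monneau's formula, $(u_i)_{x_i,r}\to p$ uniformly in $r\le\frac12$. So compactness and (22), with exponent $\kappa-\frac12$, apply to $w_i$ about $x_i$ at all these scales once $i$ is large. If the root mean square of $w_i$ were nonzero and decayed by a factor at most $2^{\kappa-1/2}$ in one dyadic step, it would do so in every later step. That contradicts $w_i=O(|x-x_i|^\kappa)$.

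Hence the root mean square of $w_i$ on $B_r(x_i)$ is at most $Cr^{\kappa-1/2}$, and the limit vanishes to order $\kappa$ at $x_*$. This forces $a\ne0$ and
$$\partial_s^jH(x_*)=0\qquad(0\le j\le\kappa-2).$$

By (21) and analyticity, these derivatives vanish on all of $\{s=t=0\}\cap B_1$. So $H|_X$ is divisible by $s^{\kappa-1}$. Every homogeneous component of $H$ of degree less than $N+\kappa$ therefore lies in $\mathcal T$. Thus $\phi(\rho)=O(\rho^{N+\kappa})$, contradicting (23).

We conclude that $D(r)=O(r^N)$ for every choice of $N$, and Proposition 11 gives $0\notin S$. This proves Theorem A. ∎

## References

[ACS] I. Athanasopoulos, L. Caffarelli, S. Salsa, *The structure of the free boundary for lower dimensional obstacle problems*, Amer. J. Math. 130 (2008).

[BB] A. Brudnyi, Yu. Brudnyi, *Remez type inequalities and Morrey–Campanato spaces on Ahlfors regular sets*, Contemp. Math. 445 (2007).

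[C] L. Caffarelli, *The regularity of free boundaries in higher dimensions*, Acta Math. 139 (1977).

[CSV] M. Colombo, L. Spolaor, B. Velichkov, *Direct epiperimetric inequalities for the thin obstacle problem and applications*, Comm. Pure Appl. Math. 73 (2020).

[DS] D. De Silva, O. Savin, *Boundary Harnack estimates in slit domains and applications to thin free boundary problems*, arXiv:1406.6039.

[F] X. Fernández-Real, *Existence of odd-frequency free boundary points in the Signorini problem*, arXiv:2611.34456.

[FiS] A. Figalli, J. Serra, *On the fine structure of the free boundary for the classical obstacle problem*, Invent. Math. 215 (2019).

[FJ] X. Fernández-Real, Y. Jhaveri, *On the singular set in the thin obstacle problem: higher order blow-ups and the very thin obstacle problem*, arXiv:1812.01515.

[FO] P. Flajolet, A. Odlyzko, *Singularity analysis of generating functions*, SIAM J. Discrete Math. 3 (1990).

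[FoS] M. Focardi, E. Spadaro, *On the measure and the structure of the free boundary of the lower dimensional obstacle problem*, Arch. Ration. Mech. Anal. 230 (2018).

[FR] X. Fernández-Real, X. Ros-Oton, *Free boundary regularity for almost every solution to the Signorini problem*, arXiv:1912.02438.

[FRS] A. Figalli, X. Ros-Oton, J. Serra, *Generic regularity of free boundaries for the obstacle problem*, Publ. Math. IHÉS 132 (2020).

[FrS] F. Franceschini, J. Serra, *Free boundary partial regularity in the thin obstacle problem*, Comm. Pure Appl. Math. 77 (2024); arXiv:2112.11104.

[FZ] F. Franceschini, W. Zatoń, *$C^\infty$ partial regularity of the singular set in the obstacle problem*, Anal. PDE 18 (2025), 199–264.

[GP] N. Garofalo, A. Petrosyan, *Some new monotonicity formulas and the singular set in the lower dimensional obstacle problem*, Invent. Math. 177 (2009).

[KN] D. Kinderlehrer, L. Nirenberg, *Regularity in free boundary problems*, Ann. Scuola Norm. Sup. Pisa 4 (1977).

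[KPS] H. Koch, A. Petrosyan, W. Shi, *Higher regularity of the free boundary in the elliptic Signorini problem*, arXiv:1406.5011.

[KRS] H. Koch, A. Rüland, W. Shi, *The variable coefficient thin obstacle problem: higher regularity*, arXiv:1605.02002.

[Le] H. Lewy, *On the coincidence set in variational inequalities*, J. Differential Geom. 6 (1972).

[PSU] A. Petrosyan, H. Shahgholian, N. Uraltseva, *Regularity of Free Boundaries in Obstacle-Type Problems*, AMS, 2012.

[Sa] M. Sakai, *Regularity of free boundaries in two dimensions*, Ann. Scuola Norm. Sup. Pisa 20 (1993).

[SY] O. Savin, H. Yu, *Contact points with integer frequencies in the thin obstacle problem*, Comm. Pure Appl. Math. 76 (2023); *Half-space solutions with 7/2 frequency in the thin obstacle problem*, Arch. Ration. Mech. Anal. 246 (2022).
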